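# Global controllability of the simplified Ericksen–Leslie system by boundary anchoring in 2D and 3D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the simplified Ericksen–Leslie system in a smooth bounded domain of dimension two or three, with either the Ginzburg–Landau penalty or the constraint $|d|=1$. The velocity satisfies the no-slip condition on the whole boundary. The only control is the Dirichlet datum of the director on an arbitrarily small open piece of the boundary. We prove that, in any positive time, this control steers any smooth state arbitrarily close in $L^2$ to any target, arbitrarily close in $C^\ell$ to any smooth trajectory, and exactly to a constant rest state. The last two statements require only that the directors be joined by a homotopy respecting the uncontrolled anchoring, which is also necessary. The controlled solutions are smooth.

**Keywords:** nematic liquid crystal flow, boundary control, global controllability, boundary layers, steady streaming.

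**AMS Subject Classification:** 93B05, 35Q35, 76A15, 76D55.

## 1. Introduction

The subject of this paper is the nematic liquid crystal flow
$$\partial_tv+v\cdot\nabla v-\Delta v+\nabla P=-\nabla\cdot(\nabla d\odot\nabla d),\qquad\nabla\cdot v=0,\tag{1.1}$$
$$\partial_td+v\cdot\nabla d=\Delta d+N(d)\tag{1.2}$$
in $Q=\Omega\times(0,T)$, with the boundary conditions
$$v=0,\qquad d=h\qquad\text{on }\Sigma=\Gamma\times(0,T),\quad\Gamma=\partial\Omega.\tag{1.3}$$
Here $v$ is the velocity, $P$ the pressure, $d$ the director, $h$ the anchoring, and $(\nabla d\odot\nabla d)_{ij}=\partial_id\cdot\partial_jd$. The physical constants are normalized to one. The director takes values in $\mathcal M\subset\mathbb R^m$, $m\ge2$, and we treat two models together:

- **(GL)** $\mathcal M=\mathbb R^m$ and $N(d)=(1-|d|^2)d$;
- **(UL)** $\mathcal M=\mathbb S^{m-1}$ and $N(d)=|\nabla d|^2d$.

The system goes back to Lin and Liu [18]. Both models contain the Navier–Stokes equations, and solutions of (UL) can blow up in two and three dimensions [16, 14].

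Cavaterra, Rocca and Wu [5] proposed to control the flow through $h$. For (GL) in two dimensions they obtained optimal controls for a tracking cost, in a ball of a regular trace space, together with first-order optimality conditions. They named the constraint $|d|=1$ as a further problem, and optimal controls for it were studied in two dimensions in [19]. These results do not say which states the anchoring can reach. The closest controllability theorem known to us is due to Roy and Takahashi [22]. It gives *local* exact controllability of (UL) to a constant state by an *interior* source in the director equation.

We answer the reachability question for large data, under the following assumptions.

- **(A1)** $\Omega\subset\mathbb R^n$, $n\in\{2,3\}$, is bounded, connected and smooth. The set $\Gamma_c\subset\Gamma$ is nonempty and relatively open, and $T>0$.
- **(A2)** $Z^*=(v^*,d^*)$ is a *route*: a smooth pair on $\overline Q$ with $\nabla\cdot v^*=0$, $v^*|_\Sigma=0$ and $d^*\in\mathcal M$, which solves (1.1)–(1.2) for $t$ near $0$ and for $t$ near $T$. No equation is imposed in between.

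A route records the initial state, the target trajectory, and the anchoring on $\Gamma\setminus\Gamma_c$, which we cannot change. In (GL), any two short trajectories compatible with that anchoring are joined by a route. In (UL), the existence of a route is a homotopy condition. It is necessary, since a controlled solution ending uniformly close to the target supplies the homotopy.

A smooth solution $Z=(v,d)$ of (1.1)–(1.3) is *admissible* if $Z=Z^*$ near $t=0$ and $h=d^*$ outside a compact subset of $\Gamma_c\times(0,T)$. Our problem is:

**(C)** *Find an admissible solution that reaches $Z^*(T)$, approximately or exactly.*

We prove the following.

1. Admissible solutions reach $Z^*(T)$ to any accuracy in any $C^\ell$ norm, while $d$ follows $d^*$ to any accuracy in $L^2(Q)$ (Theorem 5.2).
2. From every smooth initial state the reachable set is dense in $L^2$, with no topological condition (Corollary 5.3).
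3. If the route ends at a constant rest state, that state is reached exactly (Theorem 6.2).

In particular, anchoring on a small patch can prevent singularities on any given time interval, also in three dimensions. The fluid is essential for (2). If $v=0$ in (GL), the cubic term bounds $d$ on compact subsets of $\Omega$ independently of $h$.

Linearization at rest is not enough, because $d$ enters (1.1) quadratically. We instead enlarge the set of controls by fast oscillations, in the spirit of Agrachev and Sarychev [1]. A small travelling wave of anchoring produces an effective slip velocity. A travelling wave of slip produces an effective normal velocity. Oscillating normal velocities produce a slip on the rest of the wall and a drift in the bulk. Finally, the drift carries any portion of the liquid crystal to $\Gamma_c$ and back. Some of these layers have critical size and are only known to be stable at small amplitude. The admissible amplitude is independent of the underlying flow, so we can superpose finitely many layers at separated scales.

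Several ingredients have a history. Streaming near walls is due to Rayleigh [21] and Nyborg [20]; see [24] for tangential wall waves. The averaged drift equation is that of Craik and Leibovich [9]. We use Calderón's harmonic exponentials [4], and Runge approximation as in [11]. High-order expansions are justified as in [12]. Section 6 combines a quadratic expansion, as in [7], with an iteration of Lebeau–Robbiano type [17].

For the Navier–Stokes equations alone, global controllability was proved with Navier conditions in [8], and very recently with no-slip walls in [13, 25]. The proof in [13] also uses oscillating controls to generate transport, with boundary layer corrections. Our use of oscillating potential flows shares that idea, and we claim no novelty for its consequences for a Newtonian fluid. Those papers act on the velocity and do not include a director, and we do not use their results. We do not prove exact controllability to nonconstant trajectories, nor any bound on the global cost of control.

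Section 2 collects preliminaries, and Section 3 constructs the layers. Section 4 reduces the enlarged controls to the anchoring. Sections 5 and 6 treat approximate and exact controllability. The Appendix contains the stability estimates and the cell problems.

## 2. Preliminaries

### 2.1. Functional settings

Smooth means $C^\infty$ up to the boundary. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and product, and $H$ for the $L^2$ closure of divergence-free test fields. Fix $p>n+2$, so that $W^{2,1}_p(Q)\subset C([0,T];C^1(\overline\Omega))$. We use the standard regularity theory for the heat and Stokes equations [23].

Let $y=\operatorname{dist}(x,\Gamma)$, let $x'$ be the nearest boundary point, and let $\nu$ be the **inner** unit normal. A *patch* is a coordinate disc or arc in $\Gamma$. After shrinking it, we assume that $\Gamma_c$ is a patch. A *phase* is a smooth function $\phi$ on a patch such that $k=\nabla_\Gamma\phi$ has length $\kappa\in[\frac12,2]$.

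We denote by $\widetilde\Omega$ a smooth domain obtained by attaching a small bump to $\Omega$, with
$$\omega=\widetilde\Omega\setminus\overline\Omega\ne\emptyset,\qquad\Gamma\cap\widetilde\Omega\Subset\Gamma_c.$$
Throughout, $I=(t_0,t_1)$ with $0<t_0<t_1<T$.

**Lemma 2.1.** *Let $\Gamma'\subset\Gamma$ be open and $c_0>0$. Every smooth tangent field $q$ with compact support in $\Gamma'\times I$ is a finite sum $\sum c_j^2k_j$. Here $k_j=\nabla_\Gamma\phi_j$ for phases $\phi_j$ on patches $\Gamma_j\subset\Gamma'$, $c_j\in C_c^\infty(\Gamma_j\times I)$, and $|c_j|\le c_0$.*

*Proof.* Take cutoffs $\chi_i$, supported in small patches times $I$, with $\sum\chi_i^2=1$ on the support of $q$. In local normal coordinates, $\chi_i^2q$ is a sum of terms
$$\chi_i^2f\,\nabla_\Gamma\phi=\chi_i^2(M+f)\nabla_\Gamma\phi+\chi_i^2M\,\nabla_\Gamma(-\phi),\qquad M=1+\sup|f|.$$
To make the amplitudes small, split each term into many equal parts. ∎

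### 2.2. The extended state problem

For vector fields put $[X,X']=X\cdot\nabla X'-X'\cdot\nabla X$ and $(L_Xv)_i=X_j\partial_jv_i+v_j\partial_iX_j$. This is the Lie derivative of $v$ as a one-form. Hence $L_X$ maps gradients to gradients, $[L_X,L_{X'}]=L_{[X,X']}$, and $L_vv=v\cdot\nabla v+\frac12\nabla|v|^2$.

For a smooth divergence-free *drift* $b$, consider
$$\begin{aligned}&\partial_tv+v\cdot\nabla v+L_bv-\Delta v+\nabla P+\nabla\cdot(\nabla d\odot\nabla d)=0,\qquad\nabla\cdot v=0,\\&\partial_td+(v+b)\cdot\nabla d-\Delta d-N(d)=0,\end{aligned}\tag{$S_b$}$$
with boundary values $(v,d)=(g,h)$. We always assume $\int_\Gamma g\cdot\nu=0$ and $h\in\mathcal M$. In (UL), $|d|^2-1$ solves a linear homogeneous parabolic equation, so the constraint propagates from the initial and boundary values. Solutions are understood to be smooth.

We say that $Z=(v,d)$ is a *limit* of a class of solutions if, for all $\varepsilon$ and $\ell$, the class contains a solution $Z'=(v',d')$ with $Z'=Z$ for $t\le t_0$ and
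$$\|d'-d\|_{L^2(Q)}+\|Z'-Z\|_{C^\ell(\overline\Omega\times[t_1,T])}<\varepsilon.$$
A limit of limits is a limit. The next two statements are proved in the Appendix.

**Lemma 2.2.** *Let $0\le s<s'<T$.*

*(i) The linearization of $(S_b)$ at a smooth pair has a unique smooth solution vanishing for $t\le s'$, whenever the sources and boundary data are smooth, vanish for $t\le s'$, and have zero total flux.*

*(ii) Let $Z_j$ solve $(S_{b_j})$ on $[s,T]$, with $(Z_j,b_j)$ bounded in $C^\infty$. Perturb the drift and the boundary values by amounts that vanish for $t\le s'$ and tend to zero in $C^\infty$. For large $j$, the perturbed problem has a solution equal to $Z_j$ for $t\le s'$, and the difference tends to zero in $C^\infty$.*

A family depending on $\rho\to0$ is *negligible* if each of its $C^\ell$ norms is $O(\rho^M)$ for every $M$.

**Proposition 2.3 (Correction of approximate solutions).** *There is $\epsilon_1=\epsilon_1(\Omega)>0$ with the following property. Let $(v_\rho,d_\rho)$ be smooth, with each $C^\ell$ norm bounded by a power of $1/\rho$. Suppose that it satisfies $(S_b)$ and boundary conditions $(g_\rho,h_\rho)$ up to negligible errors, and equals a fixed exact solution for $t\le t_0$. Assume one of the following.*

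*(a) $|d_\rho|+|\nabla d_\rho|\le C$ and $v_\rho=\rho^{-1}W(x,t,t/\rho^2)+r_\rho$, with $|r_\rho|\le C+\epsilon_1/y$. Here $W$ is a fixed smooth harmonic gradient, periodic with mean zero in its last argument.*

*(b) $|v_\rho|+|d_\rho|\le C$ and $|\nabla d_\rho|\le C+C\rho^{-1/2}e^{-\beta y/\rho}$ for some $\beta>0$.*

*Then, for small $\rho$, there is an exact solution with boundary values $(g_\rho,h_\rho)$. Its difference from $(v_\rho,d_\rho)$ is negligible and vanishes for $t\le t_0$.*

### 2.3. Boundary layer profiles

Let $\phi$ be a phase, or let $\phi=0$ and $k=0$. Set
$$Y=\frac y\rho,\qquad\theta=\frac{\phi(x')}\rho+\frac t{\rho^2},\qquad\lambda=\sqrt{\kappa^2+i}=\alpha+i\gamma\quad(\alpha,\gamma>0).$$
A *profile* is a smooth function $U(x',t,Y,\theta)$, $2\pi$-periodic in $\theta$, whose derivatives of all orders are $O(e^{-\beta Y})$ for every $\beta<\beta_0$. The constant $\beta_0$ is fixed in Lemma 2.4. We write $\bar U=\langle U\rangle$ for the mean in $\theta$, $\tilde U=U-\bar U$, and $U|_0$ for the trace at $Y=0$.

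With $u=\rho v$ and $\nabla^\rho=\rho\nabla$, system $(S_b)$ reads
$$\begin{aligned}&\rho^2\partial_tu+u\cdot\nabla^\rho u+\rho^2L_bu-\Delta^\rho u+\nabla^\rho(\rho^2P)+\nabla^\rho\cdot(\nabla^\rho d\odot\nabla^\rho d)=0,\qquad\nabla^\rho\cdot u=0,\\&\rho^2\partial_td+(u+\rho b)\cdot\nabla^\rho d-\Delta^\rho d-\rho^2N(d)=0.\end{aligned}\tag{2.1}$$
On profiles, $\rho^2\partial_t$ acts as $\partial_\theta+\rho^2\partial_t$, and $\nabla^\rho=\nabla_0+O(\rho)$ with $\nabla_0=\nu\partial_Y+k\partial_\theta$. We put $\Delta_0=\nabla_0\cdot\nabla_0$.

We solve (2.1) by formal power series, each the sum of an outer series and a series of profiles. The outer series must solve the system by itself. Every remaining term contains a profile, and in such terms we expand the other factors by Taylor's formula in $y=\rho Y$. Vectors are taken in Cartesian components. Once all coefficients are known, Borel summation and a cutoff of the profiles in $y$ give a solution up to negligible errors.

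If the velocity profiles $U_i$ satisfy the divergence equations up to order $j$, then
$$\int_\Gamma\bar U_j|_0\cdot\nu=0.\tag{2.2}$$
Indeed, the divergence of the averaged truncated series is of higher order in $L^1(\Omega)$, so its flux is too. When $\phi=0$, (2.2) holds for every $\theta$ without averaging.

**Lemma 2.4 (Cell problems).** *There are $\beta_0,\epsilon_0>0$ such that the following hold, with $(x',t)$ as parameters.*

*(i) Let $A=W|_\Gamma+U_0$, where $U_0$ is a profile and $W(x,t,\theta)$ is smooth and periodic, with $W=0$ unless $\phi=0$. Assume $|W|+e^{\beta_0Y}(|U_0|+|\nabla_0U_0|)\le\epsilon_0$ over $\Gamma$. Given profiles $F_1,F_2,F_3$, the system*
$$\begin{aligned}&\partial_\theta U-\Delta_0U+A\cdot\nabla_0U+U\cdot\nabla_0U_0+\nabla_0\Pi=F_1,\qquad\nabla_0\cdot U=F_2,\\&\partial_\theta E-\Delta_0E+A\cdot\nabla_0E=F_3\end{aligned}\tag{2.3}$$
*has a unique solution in profiles with prescribed smooth traces $\tilde U|_0$ and $\tilde E|_0$. If $\phi=0$, only the tangential part of $\tilde U|_0$ is prescribed. Moreover $\bar U\cdot\nu=-\int_Y^\infty\bar F_2$, and for $\phi=0$ this holds without the bars.*

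*(ii) For a phase and small $|a|$, the problem*
$$\partial_\theta U-\Delta_0U+U\cdot\nabla_0U+\nabla_0\Pi=0,\qquad\nabla_0\cdot U=0,\qquad\tilde U|_0=a\kappa^{-1}k\cos\theta$$
*has a solution $U^a$, smooth in $a$, with $|U^a|+|\nabla_0U^a|\le C|a|e^{-\beta_0Y}$. Its mean is parallel to $k$, and*
$$\bar U^a|_0=-\frac{\gamma\,a^2k}{8\alpha^2(\alpha+\kappa)}+O(a^3),\qquad\int_0^\infty\bar U^a\,dY=-\frac{3\gamma\,a^2k}{16\alpha^3(\alpha+\kappa)}+O(a^3).\tag{2.4}$$

The proof is in the Appendix. The mean traces cannot be prescribed: they are determined by decay, and they carry the streaming effects.

## 3. Boundary Layers Generated by Oscillating Data

In this section $c_0>0$ depends only on $\Omega$. In particular it does not depend on the solution being approximated.

### 3.1. Travelling waves

**Proposition 3.1.** *Let $Z$ solve $(S_0)$ with boundary values $(g,h)$. Let $\phi$ be a phase on a patch $\Gamma'$, and let $c\in C_c^\infty(\Gamma'\times I)$. Then $Z$ is a limit of solutions of $(S_0)$ of each of the following kinds.*

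*(a) The boundary velocity is $g+c^2k$, and the anchoring equals $h$ off $\operatorname{supp}c$.*

*(b) The anchoring is $h$, and the boundary velocity is $g-c^2k+\varpi$. Here $\varpi$ is tangent, vanishes outside the time support of $c$, and is orthogonal in $L^2(\Gamma)$ to all Killing fields of $\Gamma$ at each time.*

*(c) Provided $|c|\le c_0$: the anchoring is $h$, and the boundary velocity equals $g$ off $\operatorname{supp}c$ and has normal component $g\cdot\nu-\operatorname{div}_\Gamma(c^2k)$.*

*Proof.* Let $\delta=\rho^{1/2}$ and $(V_0,D_0)=Z$. We seek
$$u=\rho\sum_{j\ge0}\delta^jV_j(x,t)+\sum_{j\ge0}\delta^jU_j,\qquad d=\sum_{j\ge0}\delta^jD_j(x,t)+\sum_{j\ge1}\delta^jE_j.$$
The amplitude $a(x',t)$ below will have the same support as $c$.

*Step 1. Boundary data.* In case (a), choose a smooth unit vector $\xi$ on $\Gamma'\times[0,T]$. In (UL) take it orthogonal to $h$, which is possible since this set is contractible. With $z=\delta a\cos\theta$, the anchoring is $h+z\xi$ in (GL) and $h\cos z+\xi\sin z$ in (UL). In cases (b) and (c) it is $h$. Expand it as $\sum\delta^jh_j$, and prescribe $\tilde E_j|_0=\tilde h_j$.

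Prescribe $\tilde U_j|_0=0$, except that $\tilde U_j|_0=a\kappa^{-1}k\cos\theta$ for $j=1$ in case (b) and for $j=0$ in case (c). Take $U_0=0$ in cases (a) and (b), and $U_0=U^a$ in case (c). For $j\ge1$, impose on $\Gamma$
$$D_j=\bar h_j-\bar E_j|_0,\qquad V_j=-\bar U_{j+2}|_0\ \text{ in (a), (b)},\qquad V_j=-(\bar U_{j+2}|_0\cdot\nu)\nu\ \text{ in (c)}.\tag{3.1}$$

*Step 2. The induction.* For $j\ge1$, the layer equations of order $\delta^j$ have the form (2.3) for $(U_j,E_j)$. Their sources involve profiles of lower index, and outer terms of index at most $j-2$. This is because both $\rho V_i$ and $\nabla^\rho D_i$ carry the factor $\delta^2$, and there is no profile $E_0$. If $U_0=0$, the momentum source involves only outer terms of index at most $j-3$. The divergence equation involves no outer terms.

Thus $Z$ determines the profiles up to index 2. Suppose that the profiles are known up to index $j+1$ and the outer terms up to index $j-1$. Then the data (3.1) are known, and they have zero flux by (2.2). The pair $(V_j,D_j)$ solves the linearization of $(S_0)$ at $Z$ with known sources, so Lemma 2.2(i) provides it. Lemma 2.4(i) then provides $(U_{j+2},E_{j+2})$.

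All profiles vanish off $\operatorname{supp}a$. The outer terms of positive index vanish for $t\le t_0$.

*Step 3. The boundary velocity.* In case (a), $U_1=0$ and $E_1=a\xi\operatorname{Re}e^{i\theta-\lambda Y}$. At order $\delta^2$ we get $\bar U_2\cdot\nu=0$, and the averaged tangential equation integrates to
$$\partial_Y\bar U_2=k\langle\partial_YE_1\cdot\partial_\theta E_1\rangle=-\tfrac\gamma2a^2e^{-2\alpha Y}k.$$
The formal boundary velocity is therefore $g+\bar U_2|_0=g+\frac\gamma{4\alpha}a^2k$. We take $a=c\sqrt{4\alpha/\gamma}$.

In case (b), $E_1=0$. The profile $U_1$ is the part of $U^a$ linear in $a$, and $\bar U_2$ is the quadratic part of $\bar U^a$. By (2.4), a smooth positive multiple $a$ of $c$ gives the formal boundary velocity
$$g-c^2k+\delta^{-1}a\kappa^{-1}k\cos\theta.$$
The projection of the last term onto the Killing fields is negligible, by nonstationary phase. Subtracting this projection defines $\varpi$.

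In case (c), $U_1=0$, $E_1=0$ and $U_0|_0\cdot\nu=0$. The averaged divergence equation at order $\delta^2$ is $\partial_Y\bar U_2\cdot\nu+\operatorname{div}_\Gamma\bar U_0=0$. So the formal normal velocity is
$$g\cdot\nu+\operatorname{div}_\Gamma\int_0^\infty\bar U^a\,dY.$$
By (2.4), the integral equals $-a^2f(a,\kappa)k$ with $f$ smooth and $f(0,\kappa)>0$. For $|c|\le c_0$, the equation $a\sqrt{f(a,\kappa)}=c$ has a smooth solution with $|a|\le C|c|$. This gives the stated normal component. We keep the tangential component of the summed series.

*Step 4. Exact solutions.* In case (a), the summed series satisfies hypothesis (b) of Proposition 2.3. In the other two cases $E_1=0$, so $\nabla d_\rho$ is bounded. Moreover
$$|v_\rho|\le C+(C_*c_0+C\delta)\rho^{-1}e^{-\beta_0Y/2},$$
where $C_*$ is universal. Since $\rho^{-1}e^{-\beta_0Y/2}\le2/(\beta_0y)$, hypothesis (a) holds with $W=0$ if $c_0$ is small.

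The resulting exact directors converge uniformly to $D_0$. For $t\ge t_1$ there are no profiles, so the solutions converge there in $C^\infty$. ∎

### 3.2. Oscillating potential flows

For $\varphi\in C^\infty(\Gamma)$, define the streaming field
$$\mathcal R(\varphi)=\tfrac18\nabla_\Gamma|\nabla_\Gamma\varphi|^2+\tfrac12\Delta_\Gamma\varphi\,\nabla_\Gamma\varphi=\tfrac12\operatorname{div}_\Gamma\big(\nabla_\Gamma\varphi\otimes\nabla_\Gamma\varphi-\tfrac14|\nabla_\Gamma\varphi|^2\mathrm{Id}\big).\tag{3.2}$$

**Proposition 3.2.** *Let $\Phi_1,\Phi_2$ be smooth, harmonic in $x$, and compactly supported in time in $I$, with $|\nabla\Phi_i|\le c_0$ on $\Sigma$. Let $\chi\in C^\infty(\Gamma;[0,1])$ satisfy $\chi\,\partial_\nu\Phi_i=0$. Put*
$$W=\nabla\Phi_1\cos\theta+\nabla\Phi_2\sin\theta,\qquad\theta=t/\rho^2,\qquad b_\Phi=\tfrac12[\nabla\Phi_1,\nabla\Phi_2].$$
*Every solution $Z$ of $(S_{b+b_\Phi})$ with boundary values $(g,h)$ is a limit of solutions of $(S_b)$ with anchoring $h$ and boundary velocity*
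$$g+S+\rho^{-1}(1-\chi)W.$$
*The field $S$ is tangent and vanishes outside the time support of $(\Phi_1,\Phi_2)$. If $\Phi_2=0$, then $S=\mathcal R(\Phi_1|_\Gamma)$ in the interior of $\{\chi=1\}$.*

*Proof.* Take $\phi=0$, and seek
$$u=W+\rho\sum_{j\ge0}\rho^jV_j(x,t,\theta)+\sum_{j\ge0}\rho^jU_j,\qquad d=\sum_{j\ge0}\rho^jD_j(x,t,\theta)+\sum_{j\ge1}\rho^jE_j,$$
with $(\bar V_0,D_0)=Z$ and
$$U_0=-\chi\operatorname{Re}\big[(\nabla\Phi_1-i\nabla\Phi_2)|_\Gamma\,e^{i\theta-\lambda Y}\big],\qquad\lambda=\sqrt i.$$
Since $\chi W\cdot\nu=0$, this profile solves the leading layer equation.

*Step 1. The outer equations.* Let $\mathcal F_j,\mathcal G_j$ be the coefficients of $\rho^j$ in the two left sides of $(S_b)$, evaluated at $\sum\rho^i(V_i,D_i)$ with $\theta$ frozen. Write $\equiv$ for equality modulo gradients. Because $W$ is a harmonic gradient, the outer equations are
$$\partial_\theta V_j+L_WV_{j-1}+\mathcal F_{j-2}\equiv0,\qquad\partial_\theta D_j+W\cdot\nabla D_{j-1}+\mathcal G_{j-2}=0,\qquad\nabla\cdot V_j=0.\tag{3.3}$$
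Thus $\tilde V_0$ is a gradient and $\tilde D_0=0$. The averages of (3.3) for $j=0,1$ then hold automatically.

Put $\Xi=\nabla\Phi_1\sin\theta-\nabla\Phi_2\cos\theta$, so that $\partial_\theta\Xi=W$. The oscillating part of (3.3) with index $j+1$ gives
$$\tilde V_{j+1}\equiv-L_\Xi\bar V_j+\cdots,\qquad\tilde D_{j+1}=-\Xi\cdot\nabla\bar D_j+\cdots.$$
The omitted terms depend only on $(\tilde V_j,\tilde D_j)$ and on terms of lower index. A direct computation gives
$$-\langle L_WL_\Xi\rangle=L_{b_\Phi},\qquad-\langle(W\cdot\nabla)(\Xi\cdot\nabla)\rangle=b_\Phi\cdot\nabla.$$
Recall that $L_W$ preserves gradients. Hence the average of (3.3) with index $j+2$ is the following equation for $(\bar V_j,\bar D_j)$. For $j=0$ it is $(S_{b+b_\Phi})$, which holds by assumption. For $j\ge1$ it is the linearization of $(S_{b+b_\Phi})$ at $Z$, with sources depending only on $(\tilde V_j,\tilde D_j)$ and on terms of lower index.

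*Step 2. The induction.* Suppose that $U_i$ is known for $i\le j$ and $(V_i,D_i,E_i)$ for $i<j$. We proceed in this order.

1. The divergence equation gives $U_{j+1}\cdot\nu$.
2. Equation (3.3) gives $\tilde D_j$, and gives $\tilde V_j$ up to a gradient. The gradient is fixed by $\nabla\cdot\tilde V_j=0$ and $\tilde V_j\cdot\nu=-\tilde U_{j+1}|_0\cdot\nu$. This Neumann problem is solvable by (2.2).
3. Lemma 2.4(i) gives $E_j$ with $\tilde E_j|_0=-\tilde D_j$, and then $U_{j+1}$ with $\tilde U_{j+1}|_0=-\tilde V_j$. The only outer term of index $j$ in their sources is $(V_j\cdot\nu)\partial_YU_0$. It is known, since $\bar V_j\cdot\nu$ is to equal $g\cdot\nu$ for $j=0$ and $-\bar U_{j+1}|_0\cdot\nu$ otherwise.
4. For $j\ge1$, Lemma 2.2(i) gives $(\bar V_j,\bar D_j)$ with boundary values $-(\bar U_{j+1},\bar E_j)|_0$.

The formal boundary values are those in the statement, with $S=\bar U_1|_0$. This field is tangent because $\bar U_0=0$. By induction, all profiles and all oscillating terms vanish outside the time support of $(\Phi_1,\Phi_2)$.

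For small $c_0$, hypothesis (a) of Proposition 2.3 holds. We conclude as in the preceding proof.

*Step 3. The value of $S$.* Let $\Phi_2=0$, and work where $\chi=1$. Put $X=\nabla_\Gamma\Phi_1$ and $f=\operatorname{Re}[(1-e^{-\lambda Y})e^{i\theta}]$, so that $W|_\Gamma+U_0=fX$. By incompressibility and the wall condition, the oscillating part of the total normal velocity at order $\rho$ is $-(\operatorname{div}_\Gamma X)\int_0^Yf$.

Terms linear in $U_0$ with nonoscillating coefficients have mean zero. The averaged tangential equation at order $\rho$ is therefore
$$\partial_Y^2\bar U_1=\langle f^2-\cos^2\theta\rangle\,\tfrac12\nabla_\Gamma|X|^2-\Big\langle\partial_Yf\int_0^Yf\Big\rangle X\operatorname{div}_\Gamma X.$$
The two averages equal
$$\tfrac12e^{-\sqrt2Y}-\operatorname{Re}e^{-\lambda Y}\qquad\text{and}\qquad\tfrac12\operatorname{Re}[(\lambda Y-i)e^{-\lambda Y}].$$
Their integrals against $Y\,dY$ are $\frac14$ and $-\frac12$. Since $\bar U_1|_0=\int_0^\infty Y\partial_Y^2\bar U_1\,dY$, we obtain (3.2). ∎

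## 4. Reduction of the Extended Controls to the Anchoring

### 4.1. Density lemmas

**Lemma 4.1.** *Let $b$ be smooth and divergence-free on $\overline\Omega$, with zero flux through each component of $\Gamma$. Then $b$ is a $C^\infty$ limit of finite sums of brackets $[\nabla\Phi,\nabla\Phi']$ of real entire harmonic functions.*

*Proof.* Extend $b$ to a compactly supported divergence-free field, and expand it in a Fourier series on a large torus. The series consists of modes $\eta e^{i\xi\cdot x}$ with $\xi\ne0$ and $\eta\perp\xi$. We may take $\eta$ real with $|\eta|=|\xi|$. Then $\Phi_\pm=e^{(i\xi\pm\eta)\cdot x/2}$ are harmonic, and
$$[\nabla\Phi_-,\nabla\Phi_+]=-\tfrac12|\xi|^2\eta\,e^{i\xi\cdot x}.$$
Take real and imaginary parts. ∎

**Lemma 4.2.** *Every smooth tangent field orthogonal to the Killing fields of $\Gamma$ is a $C^\infty$ limit of finite sums $\sum\mathcal R(\varphi_j)$.*

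*Proof.* These sums form a convex cone. By the Hahn–Banach theorem, it suffices to show that a distributional tangent field $X$ with $\langle X,\mathcal R(\varphi)\rangle\le0$ for all $\varphi$ is a Killing field.

Let $\operatorname{Def}X$ be its symmetric covariant derivative, and put $M=\operatorname{Def}X-\frac14(\operatorname{div}_\Gamma X)\mathrm{Id}$. By (3.2), $\langle M,\nabla_\Gamma\varphi\otimes\nabla_\Gamma\varphi\rangle\ge0$. Apply this to $j^{-1}c\cos j\psi$ and $j^{-1}c\sin j\psi$, add, and let $j\to\infty$. We get
$$\langle M,c^2\nabla_\Gamma\psi\otimes\nabla_\Gamma\psi\rangle\ge0\qquad\text{for all smooth }c,\psi.$$
So $M$ is a positive semidefinite matrix-valued measure. Its trace $(1-\frac{n-1}4)\operatorname{div}_\Gamma X$ has integral zero. Hence $M=0$, then $\operatorname{div}_\Gamma X=0$, and finally $\operatorname{Def}X=0$. ∎

**Lemma 4.3.** *Let $\Gamma_1$ be a patch, and let $\chi'\in C^\infty(\Gamma)$ vanish near $\overline\Gamma_1$. For every $\varphi\in C^\infty(\Gamma)$, there are harmonic $\Phi_j\in C^\infty(\overline\Omega)$ with $\partial_\nu\Phi_j\in C_c^\infty(\Gamma_1)$ and $\chi'\Phi_j\to\chi'\varphi$ in $C^\infty(\Gamma)$.*

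*Proof.* By duality, it suffices to show that a distribution $\Theta$ on $\Gamma$, vanishing near $\overline\Gamma_1$ and annihilating all such harmonic functions, is zero. It annihilates constants, so there is a harmonic function $z$ with Neumann datum $\Theta$. This function is smooth up to $\Gamma_1$.

Green's formula gives $\int_{\Gamma_1}zf=0$ for every $f\in C_c^\infty(\Gamma_1)$ of mean zero. So $z$ is constant on $\Gamma_1$, where also $\partial_\nu z=0$. By unique continuation $z$ is constant, and $\Theta=0$. ∎

Lemmas 4.1 and 4.2 extend to fields compactly supported in time in $I$. One first approximates such a field by a finite sum of products $f(t)X(x)$. In Lemma 4.1, the factor $f$ is absorbed into one of the potentials. In Lemma 4.2, write $f=\zeta^2(M+f)-\zeta^2M$ as in Lemma 2.1, and apply the lemma to both $X$ and $-X$.

### 4.2. The reduction theorem

**Theorem 4.4 (Anchoring reproduces all extended controls).** *Let $Z$ solve $(S_b)$ with boundary values $(g,h)$. Suppose that $b$ and $g$ are compactly supported in time in $I$ and have zero flux through each component of $\Gamma$. Then $Z$ is a limit of solutions of (1.1)–(1.3) whose anchoring equals $h$ outside a compact subset of $\Gamma_c\times I$.*

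*Proof.* We replace the solution finitely many times by an approximation, always calling the current boundary velocity $g$. Each replacement preserves the conditions on time supports and fluxes. The anchoring changes only in the last step.

*Step 1. Removal of the drift.* By Lemmas 4.1 and 2.2(ii), we may assume that $b$ is a finite sum of fields $b_\Phi$ with potentials entire in $x$. Since $b_\Phi$ is quadratic in $\Phi$, splitting into equal parts ensures $|\nabla\Phi_i|\le c_0$ on $\Sigma$. Proposition 3.2 with $\chi=0$ removes the summands one at a time. Now $b=0$.

*Step 2. Removal of the normal velocity.* Write $g\cdot\nu=\operatorname{div}_\Gamma q$, and decompose $q$ by Lemma 2.1. Repeated use of Proposition 3.1(c) makes $g$ tangent.

*Step 3. Removal of the Killing component.* Write $g=\sum c_j^2k_j$ and apply Proposition 3.1(b) to each term. The new $g$ is tangent and orthogonal to the Killing fields.

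*Step 4. Localization to $\Gamma_c$.* Choose a patch $\Gamma_1\Subset\Gamma_c$ and a cutoff $\chi$, equal to $1$ near $\Gamma\setminus\Gamma_c$ and to $0$ near $\overline\Gamma_1$. By Lemmas 4.2 and 4.3, there are finitely many potentials $\Phi^j$, harmonic in $x$ and with Neumann data supported in $\Gamma_1\times I$, such that
$$\chi\Big(g+\sum_j\mathcal R(\Phi^j|_\Gamma)\Big)$$
is as small as we wish in $C^\infty$. Subtract this field from $g$, using Lemma 2.2(ii).

Split the potentials so that $|\nabla\Phi^j|\le c_0$ on $\Sigma$. Apply Proposition 3.2 successively to the pairs $(\Phi^j,0)$, which create no drift. The resulting boundary velocity vanishes near $\Gamma\setminus\Gamma_c$.

*Step 5. Restoration of the no-slip condition.* Now $g\cdot\nu$ has compact support in $\Gamma_c\times I$ and mean zero on $\Gamma_c$. So it equals $\operatorname{div}_\Gamma q$ with $q$ compactly supported there. Repeating Step 2 inside $\Gamma_c$ makes $g$ tangent, with compact support in $\Gamma_c\times I$.

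Finally write $-g=\sum c_j^2k_j$ inside $\Gamma_c\times I$, and apply Proposition 3.1(a) to each term. The boundary velocity is then exactly zero. ∎

## 5. Global Approximate Controllability

Choose $t_0<s_0<s_1<t_1$ and $\zeta\in C_c^\infty((s_0,s_1);[0,1])$ such that the route solves (1.1)–(1.2) wherever $\zeta<1$. We may assume that $v^*=0$ on an interval $J$ where $\zeta=1$. Multiplying $v^*$ by a function of time achieves this and does not affect the results below.

### 5.1. Control of the extended problem

**Proposition 5.1.** *The route $Z^*$ is a limit of solutions of systems $(S_b)$ that satisfy the hypotheses of Theorem 4.4 and have anchoring $d^*$ outside a compact subset of $\Gamma_c\times I$.*

*Proof.* Taking the bump small, extend the route to $\widetilde\Omega$, with $v^*$ divergence-free and zero for $t\in J$, and with $d^*\in\mathcal M$. We prescribe the total transport field $w=v+b$. We then solve first for $d$, and next for $v$.

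*Step 1. A perturbation principle.* Consider in $\widetilde\Omega$ a system
$$\partial_tz=a^{ij}\partial_{ij}z+\mathcal P(x,t,z,\nabla z).\tag{5.1}$$
The coefficients $a^{ij}$ are smooth scalars, uniformly elliptic, bounded in $C^1_x$, and equal to $\delta^{ij}$ in a fixed boundary collar. The term $\mathcal P$ is a cubic polynomial in $(z,\nabla z)$ with smooth bounded coefficients.

Suppose that a fixed smooth function solves (5.1) up to an error that vanishes for $t\le s_0$ and has small $L^p$ norm $\epsilon$. Then there is a smooth exact solution within $C\epsilon$ of it in $W^{2,1}_p$, with the same boundary values and the same values for $t\le s_0$.

The constant and the smallness threshold do not depend on the time regularity of the coefficients. Indeed, the $W^{2,1}_p$ estimate holds for coefficients that are uniformly continuous in $x$ and merely measurable in $t$ [15]. Near the boundary it is the estimate for the heat equation. The assertion follows by contraction and parabolic regularity.

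*Step 2. Cutting off the defect.* Put $\mathcal A(d)=\Delta d+N(d)-v^*\cdot\nabla d$ and $G=\partial_td^*-\mathcal A(d^*)$. Write $G=\mathsf Ad^*$, where $\mathsf A(x,t)$ is an infinitesimal rigid motion of $\mathcal M$:

- in (UL), $\mathsf A$ is the skew matrix $G\otimes d^*-d^*\otimes G$;
- in (GL), $\mathsf A$ is the translation field $z\mapsto G$, regarded as a matrix in homogeneous coordinates.

Note that $(1-\zeta)\mathsf A=0$ in $\Omega$. Sources of the form $\mathsf Ad$ preserve the constraint $d\in\mathcal M$.

Choose $\chi\in C_c^\infty(\widetilde\Omega;[0,1])$ close to $1$ in $L^p$. Step 1 gives a solution $d^\chi$, close to $d^*$ in $W^{2,1}_p$, of
$$\partial_td^\chi=\mathcal A(d^\chi)+(1-\zeta+\zeta\chi)\mathsf Ad^\chi.\tag{5.2}$$
We now fix $\chi$.

*Step 3. Moving the source out of $\Omega$.* Each point of $\widetilde\Omega$ has a neighbourhood that can be carried into $\omega$ by a compactly supported volume-preserving isotopy, since $\widetilde\Omega$ is connected. By compactness, we can write $\chi=\sum\chi_l$ and find a smooth loop $\Psi^0(s)$, $0\le s\le1$, of such diffeomorphisms with two properties. It equals the identity near $s=0$ and $s=1$. For $s$ in some interval $J_l$, it maps $\operatorname{supp}\chi_l$ into $\omega$.

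Fix $\mu\in(0,1)$, and divide $[s_0,s_1]$ into intervals of equal length $\epsilon$. During the first fraction $\mu$ of each interval, let $\Psi_t$ run through the loop. At all other times, let $\Psi_t$ be the identity. Let $w_\epsilon$ be the velocity field of $\Psi_t$, and put $w=v^*+w_\epsilon$.

Choose smooth functions $\vartheta_l$ of $(t-s_0)/\epsilon$, periodic with mean one and supported in the times corresponding to $J_l$. Set $\hat{\mathsf A}=\zeta\sum_l\vartheta_l\chi_l\mathsf A$. Then $\hat{\mathsf A}\circ\Psi_t^{-1}$ is supported in $\omega$. We shall solve
$$\partial_td+w_\epsilon\cdot\nabla d=\mathcal A(d)+(1-\zeta)\mathsf Ad+(\hat{\mathsf A}\circ\Psi_t^{-1})d.\tag{5.3}$$
In $\Omega$, this is the director equation with transport field $w$ and no source.

Define rigid motions $R(x,t)$ by $\partial_tR=(\hat{\mathsf A}-\zeta\chi\mathsf A)R$, with $R=\mathrm{Id}$ for $t\le s_0$. The coefficient has mean zero in the fast time. An integration by parts and Gronwall's lemma give $R-\mathrm{Id}=O_\mu(\epsilon)$, together with all $x$-derivatives.

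Substitute $d\circ\Psi_t=Rz$. The large terms cancel, and (5.3) becomes
$$R\,\partial_tz=\big[\mathcal A(d)+(1-\zeta)\mathsf Ad\big]\circ\Psi_t+\zeta\chi\mathsf ARz.$$
This has the form (5.1). Once $\epsilon$ is small in terms of $\mu$, its bounds are independent of both parameters, because $\Psi_t$ ranges over a fixed loop. When $\Psi_t$ is the identity, its coefficients differ from those of (5.2) by $O_\mu(\epsilon)$.

Thus $d^\chi$ solves it up to an error $O(\mu^{1/p})+O_\mu(\epsilon)$ in $L^p$. Choose $\mu$ small and then $\epsilon$ small. Step 1 gives a solution $z$ close to $d^\chi$, and hence a solution $d$ of (5.3).

This $d$ is uniformly bounded, and it is uniformly close to $d^*$ outside a set of times of measure $O(\mu)$. So it is close to $d^*$ in $L^2$. For $t\ge s_1$, the maps $d$ and $d^*$ solve the same equation with the same values on $\partial\widetilde\Omega$, and they are close in $W^{2,1}_p$. They are therefore close in $C^\infty$ for $t\ge s_2$, where $s_2\in(s_1,t_1)$ is fixed.

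*Step 4. The velocity.* Let $F^*$ be the residual of the route in the momentum equation. Choose the pressure so that $(1-\zeta)F^*=0$ in $\Omega$. There is an interval $J'\subset J$ on which $w=0$. For $F\in C_c^\infty(\omega\times J')$, solve the linear problem
$$\partial_tv+L_wv-\Delta v+\nabla P=-\nabla\cdot(\nabla d\odot\nabla d)+(1-\zeta)F^*+F,\qquad\nabla\cdot v=0$$
in $\widetilde\Omega$, with $v=v^*$ on $\partial\widetilde\Omega$ and for $t\le s_0$.

We claim that the states $v(s_2)-v^*(s_2)$ are dense in $H(\widetilde\Omega)$. Otherwise, an adjoint solution $\psi$ with $\psi(s_2)\ne0$ vanishes on $\omega\times J'$. On $J'$ it solves the backward Stokes system. Its curl is then analytic in $x$, and so vanishes identically. Hence $\psi$ is harmonic, and $\psi=0$ on $J'$. The adjoint operator is the Stokes operator plus a first-order term with bounded coefficients, so backward uniqueness [2] gives $\psi(s_2)=0$. This is a contradiction.

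Choose $F$ so that $\|v(s_2)-v^*(s_2)\|$ is small. For $t\ge s_2$ we have $w=v^*$. By parabolic smoothing, $v-v^*$ is small in $C^\infty$ for $t\ge s_3$, where $s_3\in(s_2,t_1)$ is fixed.

*Step 5. Conclusion.* In $\Omega$, the pair $(v,d)$ solves $(S_b)$ with $b=w-v$. Both $b$ and $v$ vanish on $\Gamma\setminus\widetilde\Omega$, so their fluxes through each component of $\Gamma$ are zero.

For $t\ge s_3$, the drift and the deviations of the boundary values from those of $Z^*$ are small in $C^\infty$. Switch them off before time $t_1$ by Lemma 2.2(ii). In (UL), project the interpolated anchoring onto the sphere. ∎

### 5.2. The main approximation theorem

**Theorem 5.2 (Global approximate controllability).** *Assume (A1)–(A2), in either model. For every $\varepsilon>0$ and every $\ell$, there is an admissible solution $Z=(v,d)$ with*
$$\|d-d^*\|_{L^2(Q)}+\|Z(T)-Z^*(T)\|_{C^\ell(\overline\Omega)}<\varepsilon.$$

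*Proof.* Combine Proposition 5.1 with Theorem 4.4. ∎

**Corollary 5.3 (Arbitrary targets).** *Assume (A1). Let $\bar h$ be a smooth $\mathcal M$-valued anchoring. Let $(v_0,d_0)$ be smooth, with $\nabla\cdot v_0=0$, $d_0\in\mathcal M$, and $(v_0,d_0)=(0,\bar h(0))$ on $\Gamma$. Consider the solutions of (1.1)–(1.3) with this initial state that are smooth for $t>0$ and have $h=\bar h$ outside a compact subset of $\Gamma_c\times(0,T)$. Their final states are dense in $H\times L^2(\Omega;\mathcal M)$.*

*Proof.* With anchoring $\bar h$, there is a $W^{2,1}_p$ solution for a short time, smooth for $t>0$. We start the route on this solution at a small positive time. By homotopy extension, continue its director up to time $T$ as a smooth $\mathcal M$-valued map $d^\sharp$ with boundary values $\bar h$.

Let $(v_\Omega,d_\Omega)$ be a target. Approximate $v_\Omega$ by a divergence-free test field $v_1$. Approximate $d_\Omega$ by a map that is constant on each of finitely many small disjoint cubes filling most of $\Omega$.

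On each cube, choose a path of rigid motions of $\mathcal M$ from the identity to one that carries the value of $d^\sharp(T)$ at the centre to that constant. Compose the path with a cutoff function of the cube. This gives a smooth field $R(x)$, homotopic to the identity relative to $\Gamma$, with $R\,d^\sharp(T)$ close to $d_\Omega$ in $L^2$.

For small $\tau$, the solution with anchoring $\bar h$ starting from $(v_1,R\,d^\sharp(T-\tau))$ at time $T-\tau$ exists up to $T$. It stays uniformly close to its initial value, so it is the end of a route. Apply Theorem 5.2. ∎

**Remark 5.4.** In (GL), the director of the route can also be chosen close to any given element of $L^2(Q)$. Consider the cost functional of [5] with smooth initial data, and with zero weights on the distributed velocity term and on the control. Its optimal value therefore tends to zero as the radius of the admissible ball tends to infinity, whatever the targets.

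## 6. Exact Controllability to Rest

Let $d_*$ be a constant unit vector. Write $d=d_*+e$ in (GL), and $d=(1-|e|^2)^{1/2}d_*+e$ with $e\perp d_*$ in (UL). For $z=(v,e)$, the system becomes
$$\begin{aligned}\partial_tv-\Delta v+\nabla P&=-v\cdot\nabla v-\nabla\cdot(\nabla e\odot\nabla e)+O_3,\\\partial_te-\Delta e+Be&=-v\cdot\nabla e+\mathcal B(e)+O_3.\end{aligned}\tag{6.1}$$
In (GL), $B=2d_*\otimes d_*$ and $\mathcal B$ is a quadratic form. In (UL) both vanish. The symbol $O_3$ denotes smooth maps from a ball of $W^{2,1}_p$ to $L^p$ that vanish to third order. Let $X$ be the space of $z\in W^{2-2/p}_p(\Omega)$ with $z|_\Gamma=0$ and $\nabla\cdot v=0$.

We use two published results: [6] for the Stokes system and [10] for the heat equation. In $\widetilde\Omega$, with homogeneous Dirichlet conditions, any initial datum $z_0$ in $H(\widetilde\Omega)$, respectively $L^2(\widetilde\Omega)$, can be driven to zero in time $\tau\le1$ by a force supported in $\omega$ whose $L^2$ norm is at most $e^{C/\tau}\|z_0\|$.

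### 6.1. One step of the iteration

**Proposition 6.1.** *For every $\ell$ there are $\sigma,C_1>0$ with the following property. Let $0<\tau\le1$ and $\|z_0\|_X\le\eta\le e^{-C_1/\tau}$. Then there is $h'\in C_c^\infty(\Gamma_c\times(0,\tau))$ such that (6.1), with $z(0)=z_0$ and boundary values $(0,h')$, has a solution on $(0,3\tau)$ satisfying*
$$\|h'\|_{C^\ell}+\|z\|_{W^{2,1}_p}\le\eta^{1/4},\qquad\|z(3\tau)\|_X\le\eta^{1+\sigma}.$$

*Proof.* Write $\eta=\rho^L$ and $\rho=\mu^K$. We fix $K$ large, then $L$ large, and then $C_1$ large. The last choice makes $\mu$ small and ensures $e^{C/\tau}\le\mu^{-1/8}$ for the finitely many constants $C$ that occur.

Call a function *tame* if its $C^j$ norms are at most $C_j\mu^{-C(j+1)}$, where $C$ is independent of $j$, $K$ and $L$.

*Step 1. Linear controls.* Let $(\psi,\pi)$ be any solution of the backward Stokes system in $\Omega$ with $\psi|_\Gamma=0$ and $\|\psi(2\tau)\|\le1$. On $[0,\tau]$, its $C^j$ norms are bounded by powers of $1/\tau$, and it is tame. For tangent fields $g,q$, set
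$$\Lambda(g,q)=\int_0^\tau\!\!\int_\Gamma(g\cdot\partial_\nu\psi+q\cdot\nabla_\Gamma\pi).$$
A Stokes solution $u$ with boundary velocity $g+(\operatorname{div}_\Gamma q)\nu$, supported in $(0,\tau)$, satisfies
$$(u,\psi)(2\tau)=(u,\psi)(0)+\Lambda(g,q).$$

Extend $v_0/\eta$ by zero to $\widetilde\Omega$, drive it to zero in time $\tau/2$, and take the trace on $\Gamma$. This gives $L^2$ fields $g,q$ of norm at most $e^{C/\tau}$, supported over a fixed compact subset of $\Gamma_c$, with $(v_0/\eta,\psi(0))+\Lambda(g,q)=0$. Shift them in time by $2\mu$ and mollify at scale $\mu$. We obtain tame fields, compactly supported in $\Gamma_c\times(0,\tau)$, such that
$$|(v_0/\eta,\psi(0))+\Lambda(g,q)|\le\mu^{1/2}\qquad\text{for all such }\psi.\tag{6.2}$$

The same argument applies to the heat equation, after multiplication by $e^{Bt}$. It gives a tame $h_2\in C_c^\infty(\Gamma_c\times(0,\tau))$ such that the solution of $\partial_te-\Delta e+Be=0$, with initial value $e_0/\eta$ and boundary value $h_2$, has $L^2$ norm at most $\mu^{1/2}$ at time $2\tau$.

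*Step 2. The effect of one wave.* Let $\phi$ be a phase, let $c$ be a tame amplitude supported in its patch times $(0,\tau)$, and let $\rho^3\le r\le\rho$. Define $Y$ and $\theta$ with $r$ in place of $\rho$. Let $f$ solve the scalar heat equation with zero initial value and boundary value $c\cos\theta$.

Up to a cutoff in $y$, the function $f$ has the expansion
$$\operatorname{Re}\Big[\Big(c+\sum_{j\ge1}r^jc_j\Big)e^{i\theta-\lambda Y}\Big].$$
Here $c_j$ is the polynomial in $Y$, vanishing at $Y=0$, that solves $-\partial_Y^2c_j+2\lambda\partial_Yc_j=$ (terms of lower index). It involves at most $j$ derivatives of $c$. For large $K$ we have $r\mu^{-C}\le r^{1/2}$, so the truncations approximate $f$ to any power of $\rho$ in any fixed $C^j$ norm. In particular, $f$ is negligible for $t\ge\tau$.

Define
$$\mathcal Q(f)=\int_0^{2\tau}\!\!\int_\Omega\nabla f\otimes\nabla f:\nabla\psi=-\int_0^{2\tau}\!\!\int_\Omega\partial_tf\,\nabla f\cdot\psi.$$
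Terms that oscillate in time are negligible, by integration by parts. The nonoscillating part of $\partial_tf\,\nabla f$ is
$$r^{-3}\Big[\tfrac12c^2e^{-2\alpha Y}(k-\gamma\nu)+r\,m_1+O(r^2\mu^{-C}e^{-Y/2})\Big],$$
where $e^{2\alpha Y}m_1$ is a polynomial in $Y$ with tame coefficients.

Expand $\psi=rY\psi'+\frac12r^2Y^2\psi''+O(r^3Y^3\mu^{-C})$. The Stokes equations and $\psi|_\Gamma=0$ give, on $\Gamma$,
$$\psi'\cdot\nu=0,\qquad\psi''\cdot\nu=-\operatorname{div}_\Gamma\psi',\qquad\psi''=\nabla\pi-(\Delta y)\psi'.$$
Integrate in $Y$, and integrate the term containing $\operatorname{div}_\Gamma\psi'$ by parts on $\Gamma$. We find
$$\mathcal Q(f)=\Lambda\Big(-\frac{c^2k}{8\alpha^2r}+g_c,\ -\frac{c^2k}{16\alpha^3}\Big)+O(r\mu^{-C}).\tag{6.3}$$
The tangent field $g_c$ is tame, supported in $\operatorname{supp}c$, and independent of $r$ and $\psi$.

*Step 3. Superposition.* If no smallness is required, the proof of Lemma 2.1 decomposes a tame field into a bounded number of terms with tame amplitudes.

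First choose waves with $r_j=\rho/j$ and
$$-\sum_j\frac{c_j^2k_j}{16\alpha_j^3}=q.$$
By (6.3), their total contribution is $\Lambda(g_1,q)+O(\rho\mu^{-C})$, where $\rho g_1$ is tame.

Next choose waves with $r'_j=\rho^2/j$ and
$$-\sum_j\frac{c_j'^2k_j'}{8\alpha_j'^2}=\rho(g-g_1),$$
and multiply each by $(r_j'/\rho)^{1/2}$. Their total contribution is $\Lambda(g-g_1,0)+O(\rho\mu^{-C})$.

The time frequencies of distinct waves differ by at least $\rho^{-2}$, so the cross terms in $\mathcal Q$ are negligible. Let $e_1$ be the sum of all these waves. For large $K$,
$$|\mathcal Q(e_1)-\Lambda(g,q)|+\|e_1^2\|_{L^2(\Omega\times(0,3\tau))}\le\mu^{1/2},\qquad\|e_1\|_{C^j}\le C_j\rho^{-4j-1},\tag{6.4}$$
and $e_1$ is negligible for $t\ge\tau$.

*Step 4. The nonlinear problem.* Fix a unit vector $\xi\perp d_*$, so that $B\xi=0$. Set
$$h'=\eta^{1/2}e_1|_\Gamma\,\xi+\eta h_2.$$
Let $z_2$ solve the linear part of (6.1) with initial value $z_0/\eta$, boundary values $(0,h_2)$, and sources $-\nabla\cdot(\nabla e_1\otimes\nabla e_1)$ and $e_1^2\mathcal B(\xi)$.

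The velocity of $z_2$, paired with $\psi$ at time $2\tau$, equals $(v_0/\eta,\psi(0))+\mathcal Q(e_1)$. By Step 1 and (6.4), $\|z_2(2\tau)\|\le C\mu^{1/2}$. Parabolic smoothing then gives $\|z_2(3\tau)\|_X\le\mu^{1/3}$.

The function $z_a=\eta^{1/2}(0,e_1\xi)+\eta z_2$ has $W^{2,1}_p$ norm at most $\eta^{1/2}\rho^{-C}$. It solves (6.1) up to an error of $L^p$ norm at most $\eta^{3/2}\rho^{-C}$. The exponent $C$ does not depend on $L$.

For large $L$, maximal regularity and contraction give an exact solution within $\eta\mu$ of $z_a$. The first estimate of the proposition follows, with $L$ depending on $\ell$. Also $\|z(3\tau)\|_X\le\eta\mu^{1/4}$, so we may take $\sigma=1/(4KL)$. ∎

### 6.2. The exact controllability theorem

**Theorem 6.2 (Global exact controllability to rest).** *Assume (A1)–(A2), in either model. Suppose that $Z^*=(0,d_*)$ near $t=T$, where $d_*$ is a constant unit vector. Then there is an admissible solution, smooth on $\overline Q$, which equals $(0,d_*)$ near $t=T$.*

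*Proof.* Choose $T'>0$ such that the route is at rest on $[T-3T',T]$.

Fix $\ell$, and apply Proposition 6.1 repeatedly with $\tau=|\log\eta|^{-1/2}$. This is allowed once $\eta$ is small. Each application multiplies $|\log\eta|$ by $1+\sigma$, so all subsequent applications together take time at most $C_\ell|\log\eta|^{-1/2}$.

Choose thresholds $\eta_\ell\downarrow0$, $\ell\ge1$, below which the proposition applies with index $\ell$ and this time is at most $2^{-\ell}T'$. By Theorem 5.2, we can reach a state of $X$-norm less than $\eta_1$ at time $T-2T'$. From there, iterate Proposition 6.1, using the index $\ell$ while $\eta_{\ell+1}<\eta\le\eta_\ell$.

The iteration takes total time at most $T'$, and the $W^{2,1}_p$ norms of the pieces are summable. At the accumulation time we have $z=0$, and we continue by zero.

Every $C^\ell$ norm of the successive controls tends to zero, so the full anchoring is smooth. Parabolic regularity shows that the solution is smooth as well. ∎

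For example, let the uncontrolled anchoring be $d_*$. Then every smooth initial state of (GL) can be brought exactly to rest in any positive time. For (UL), this is possible if and only if $d_0$ is homotopic to $d_*$ relative to $\Gamma\setminus\Gamma_c$. As in Corollary 5.3, one starts the route after a short free evolution.

## 7. Appendix

### 7.1. Proofs of Proposition 2.3 and Lemma 2.2

Solving a stationary Stokes problem and a Dirichlet problem at each time removes the errors in the divergence and in the boundary values. The errors in the equations remain negligible.

We seek the solution as $(v_\rho+w,d_\rho+e)$, where $(w,e)$ vanishes on $\Sigma$ and for $t\le t_0$, and $\nabla\cdot w=0$. The linearized system is
$$\begin{aligned}&\partial_tw-\Delta w+\nabla\pi+v_\rho\cdot\nabla w+w\cdot\nabla v_\rho+L_bw+\nabla\cdot(\nabla d_\rho\odot\nabla e+\nabla e\odot\nabla d_\rho)=F,\\&\partial_te-\Delta e+(v_\rho+b)\cdot\nabla e+w\cdot\nabla d_\rho-N'(d_\rho)e=G.\end{aligned}\tag{7.1}$$
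We first prove that, uniformly in $\rho$,
$$\|(w,e)\|_{L^2(Q)}\le C\|(F,G)\|_{L^2(Q)}.\tag{7.2}$$
Let $C_H$ be the constant in Hardy's inequality $\|w/y\|\le C_H\|\nabla w\|$, and take $\epsilon_1=1/(4C_H)$.

*Case (a).* Testing the second equation with $e$ gives
$$\tfrac d{dt}\|e\|^2+\|\nabla e\|^2\le C(\|e\|^2+\|w\|^2+\|G\|^2).\tag{7.3}$$
For the first equation, Hardy's inequality gives
$$|(w\cdot\nabla r_\rho,w)|=|(w\cdot\nabla w,r_\rho)|\le\tfrac14\|\nabla w\|^2+C\|w\|\|\nabla w\|.$$

The remaining large term is $\rho^{-1}(\nabla W\,w,w)$, which we remove by modifying the energy. Let $\mathbb P_\rho$ be the orthogonal projection onto the Stokes eigenfunctions with eigenvalue at most $\rho^{-2}$. Then
$$\|w-\mathbb P_\rho w\|\le\rho\|\nabla w\|,\qquad\|\nabla\mathbb P_\rho f\|\le\rho^{-1}\|f\|.$$
Let $\Xi$ be the mean-zero primitive of $W$ in its periodic argument. Define the self-adjoint operator $K=\rho\,\mathbb P_\rho(\nabla\Xi)\mathbb P_\rho$. It satisfies
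$$\rho^{-1}\|Kw\|+\|\nabla Kw\|\le C\|w\|,\qquad(K'w,w)=\rho^{-1}(\nabla W\,w,w)+O(\|w\|\|\nabla w\|),$$
where $K'$ is its time derivative.

Test the first equation with $w+2Kw$. Apart from the time derivative, every term involving $Kw$ is bounded by $C\|w\|(\|\nabla w\|+\|\nabla e\|+\|F\|)$. For the terms with $\rho^{-1}W$, this follows from the bound on $\|Kw\|$. For those with $r_\rho$, it follows from integration by parts and Hardy's inequality. The large term cancels against $(K'w,w)$, and we obtain
$$\tfrac d{dt}\big[\tfrac12\|w\|^2+(Kw,w)\big]+\tfrac12\|\nabla w\|^2\le C(\|w\|^2+\|\nabla e\|^2+\|F\|^2).$$
The bracket is comparable to $\|w\|^2$ for small $\rho$. Adding a large multiple of (7.3) and applying Gronwall's lemma proves (7.2).

*Case (b).* The trace inequality on surfaces parallel to $\Gamma$, and Hardy's inequality, give
$$\big\||\nabla d_\rho|f\big\|^2\le C\|f\|\|f\|_{H^1},\qquad\big\||\nabla d_\rho|^2e\big\|\le C\|\nabla e\|.$$
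Test (7.1) with $w$ and $-\Delta e$. The coupling terms are bounded by a constant times
$$\|\nabla e\|^{1/2}\|\Delta e\|^{1/2}(\|\nabla w\|+\|\Delta e\|)+\|w\|^{1/2}\|\nabla w\|^{1/2}\|\Delta e\|.$$
Since $v_\rho$ is bounded, Young's inequality gives
$$\tfrac d{dt}(\|w\|^2+\|\nabla e\|^2)\le C(\|w\|^2+\|\nabla e\|^2+\|F\|^2+\|G\|^2).$$
This proves (7.2) again.

*Higher norms and the nonlinear problem.* For even $s\ge4$, let
$$\mathcal H^s=L^2(0,T;H^s)\cap H^{s/2}(0,T;L^2).$$
This space is an algebra. Apply maximal regularity first to the equation for $e$, and then to the equation for $w$. The only second-order coupling is $\nabla^2e$ in the latter. All other terms are of lower order, with coefficients bounded by powers of $1/\rho$. Interpolation and (7.2) yield
$$\|(w,e)\|_{\mathcal H^{s+2}}\le C_s\rho^{-M_s}\|(F,G)\|_{\mathcal H^s}.$$
The method of continuity gives solvability of (7.1) in these spaces.

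The nonlinear remainder is a polynomial in $(w,\nabla w,e,\nabla e,\nabla^2e)$ without constant or linear part. Its coefficients are bounded by powers of $1/\rho$. Since the residual is negligible, the contraction principle applies in a ball of $\mathcal H^{s+2}$ of radius $\rho^M$, for every large $M$. Uniqueness and parabolic regularity show that the solution is independent of $s$ and $M$, and is smooth. This proves Proposition 2.3.

The same argument with $\rho=1$ and $W=0$ proves Lemma 2.2. There the coefficients are bounded, and the smallness comes from the perturbation of the data. ∎

### 7.2. Proof of Lemma 2.4

*(i)* First let $A=U_0=0$. The mean parts are found by integration from infinity. For instance,
$$\bar U\cdot\nu=-\int_Y^\infty\bar F_2,\qquad\bar E=-\int_Y^\infty\!\!\int_{Y'}^\infty\bar F_3.$$
These operations are bounded in Sobolev spaces with weight $e^{\beta Y}$, for $\beta>0$.

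For the oscillating parts, Poincaré's inequality in $\theta$ is available. If $\phi$ is a phase, the Lax–Milgram theorem and Stokes regularity show that
$$(U,\Pi)\mapsto(\partial_\theta U-\Delta_0U+\nabla_0\Pi,\ \nabla_0\cdot U,\ U|_0)$$
is an isomorphism from $H^2\times H^1$ onto $L^2\times H^1\times H^{3/2}$, for functions of mean zero in $\theta$ on the half-cylinder. The scalar problem is analogous.

If $\phi=0$, then $U\cdot\nu$ and $\Pi$ are found by integration in $Y$. The other components are governed by $\partial_\theta-\partial_Y^2$. By Fourier series, this operator is an isomorphism onto $L^2$ from the mean-zero functions with $\partial_\theta U,\partial_Y^2U\in L^2$ and $U|_0=0$.

Conjugation by $e^{\beta Y}$ changes these operators by $O(\beta)$. So there is $\beta_0\in(0,\frac12]$ such that the problem is uniformly invertible in the weighted spaces for $\beta_0/2\le\beta\le\beta_0$. The terms containing $A$ and $U_0$ are perturbations of norm $O(\epsilon_0)$, and a Neumann series gives the solution.

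The solution depends smoothly on $(x',t)$ and on translations in $\theta$. The equations then give all derivatives in $Y$.

*(ii)* The implicit function theorem in the same spaces, with weight $e^{\beta_0Y}$, gives $U^a$ with values in the plane spanned by $k$ and $\nu$. Its smoothness and the bound follow as in (i).

Let $u_1,u_2$ be its components along $k/\kappa$ and $\nu$. Then $\bar u_2=0$ and $\partial_Y\bar u_1=\langle u_1u_2\rangle$. Consequently
$$\bar u_1|_0=-\int_0^\infty\langle u_1u_2\rangle\,dY,\qquad\int_0^\infty\bar u_1\,dY=-\int_0^\infty Y\langle u_1u_2\rangle\,dY.$$
To first order in $a$, we have $(u_1,u_2)=(\partial_Y\Psi,-\kappa\partial_\theta\Psi)$ with
$$\Psi=a\operatorname{Re}\Big[\frac{e^{-\kappa Y}-e^{-\lambda Y}}{\lambda-\kappa}\,e^{i\theta}\Big].$$
Hence
$$\langle u_1u_2\rangle=\frac{\kappa a^2}{2|\lambda-\kappa|^2}\Big[\gamma e^{-2\alpha Y}-\operatorname{Im}\big((\lambda-\kappa)e^{-(\lambda+\kappa)Y}\big)\Big]+O(a^3e^{-\beta_0Y}).$$
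Since $\alpha^2-\gamma^2=\kappa^2$, we have $|\lambda\pm\kappa|^2=2\alpha(\alpha\pm\kappa)$. The integrals of the bracket against $dY$ and $Y\,dY$ are therefore
$$\frac{\gamma(\alpha-\kappa)}{2\alpha(\alpha+\kappa)}\qquad\text{and}\qquad\frac{3\gamma(\alpha-\kappa)}{4\alpha^2(\alpha+\kappa)}.$$
This gives (2.4). ∎

## References

1. A. Agrachev, A. Sarychev, Navier–Stokes equations: controllability by means of low modes forcing, *J. Math. Fluid Mech.* 7 (2005).
2. C. Bardos, L. Tartar, Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines, *Arch. Ration. Mech. Anal.* 50 (1973).
3. J.-M. Coron, *Control and Nonlinearity*, AMS, 2007 (general background).
4. A. P. Calderón, On an inverse boundary value problem, *Seminar on Numerical Analysis and its Applications to Continuum Physics*, Rio de Janeiro, 1980.
5. C. Cavaterra, E. Rocca, H. Wu, Optimal boundary control of a simplified Ericksen–Leslie system for nematic liquid crystal flows in 2D, *Arch. Ration. Mech. Anal.* 224 (2017); arXiv:1609.03861.
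6. F. W. Chaves-Silva, G. Lebeau, Spectral inequality and optimal cost of controllability for the Stokes system, *ESAIM Control Optim. Calc. Var.* 22 (2016).
7. J.-M. Coron, E. Crépeau, Exact boundary controllability of a nonlinear KdV equation with critical lengths, *J. Eur. Math. Soc.* 6 (2004).
8. J.-M. Coron, F. Marbach, F. Sueur, Small-time global exact controllability of the Navier–Stokes equation with Navier slip-with-friction boundary conditions, *J. Eur. Math. Soc.* 22 (2020).
9. A. Craik, S. Leibovich, A rational model for Langmuir circulations, *J. Fluid Mech.* 73 (1976).
10. E. Fernández-Cara, E. Zuazua, The cost of approximate controllability for heat equations: the linear case, *Adv. Differential Equations* 5 (2000).
11. O. Glass, T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation, *J. Math. Pures Appl.* 93 (2010).
12. O. Guès, Perturbations visqueuses de problèmes mixtes hyperboliques et couches limites, *Ann. Inst. Fourier* 45 (1995).
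13. F. Huang, Z. Liu, Y. Zhuo, Global controllability of the Navier–Stokes equations with no-slip walls, arXiv:2612.21185.
14. T. Huang, F.-H. Lin, C. Liu, C. Wang, Finite time singularity of the nematic liquid crystal flows in dimension three, *Arch. Ration. Mech. Anal.* 221 (2016).
15. N. V. Krylov, Parabolic and elliptic equations with VMO coefficients, *Comm. Partial Differential Equations* 32 (2007).
16. C.-C. Lai, F.-H. Lin, C. Wang, J. Wei, Y. Zhou, Finite time blowup for the nematic liquid crystal flow in dimension two, *Comm. Pure Appl. Math.* 75 (2022).
17. G. Lebeau, L. Robbiano, Contrôle exact de l'équation de la chaleur, *Comm. Partial Differential Equations* 20 (1995).
18. F.-H. Lin, C. Liu, Nonparabolic dissipative systems modeling the flow of liquid crystals, *Comm. Pure Appl. Math.* 48 (1995).
19. Q. Liu, C. Wang, X. Zhang, J. Zhou, On optimal boundary control of Ericksen–Leslie system in dimension two, arXiv:1811.03512.
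20. W. L. Nyborg, Acoustic streaming near a boundary, *J. Acoust. Soc. Amer.* 30 (1958).
21. Lord Rayleigh, On the circulation of air observed in Kundt's tubes, and on some allied acoustical problems, *Philos. Trans. Roy. Soc. London* 175 (1884).
22. A. Roy, T. Takahashi, Controlling a nematic liquid crystal flow through its director field, arXiv:2612.38575.
23. V. A. Solonnikov, Estimates for solutions of nonstationary Navier–Stokes equations, *J. Soviet Math.* 8 (1977).
24. V. A. Vladimirov, Viscous flows in a half space caused by tangential vibrations on its boundary, *Stud. Appl. Math.* 121 (2008).
25. *Small time global controllability of Navier–Stokes equations*, preprint, arXiv:2612.24492.
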